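\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sn}{\mathbb{S}^{n-1}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dive}{div}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\title[The sharp fractional Minkowski inequality]{The total chord measure along a curvature flow and the sharp fractional Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, in every dimension and for every $0<s<1$, balls are the only convex bodies of given surface area with least total fractional mean curvature. This determines the best constant in the fractional Aleksandrov--Fenchel inequality of Cabr\'e, Cozzi and Csat\'o, and the convex minimizers of the fractional Willmore energies. The proof uses a normalized curvature flow and gives stability with the optimal exponent. We also show that, without convexity, the inequality fails with every constant when $s<(n-1)/n$.
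\end{abstract}

\maketitle

\section{Introduction}
\label{Sec1}

The Aleksandrov--Fenchel inequalities compare the total masses of the area measures of a convex body. One of the most useful among them is Minkowski's inequality between total mean curvature and surface area. Let $\Omega\subset\R^n$ be a convex body with surface area $S(\Omega)$, and let $r_\Omega$ be the radius of a ball with the same surface area. If $\pO$ is smooth and $H$ is the sum of its principal curvatures, then
\begin{equation}\label{Mink}
\frac{1}{S(\Omega)}\int_{\pO}H\,d\sigma\ \ge\ \frac{n-1}{r_\Omega}.
\end{equation}
See Schneider \cite{S14} for its history, and Guan--Li \cite{GL09} for a proof by the inverse mean curvature flow.

The mean curvature has a nonlocal counterpart, which comes from the work of Caffarelli--Roquejoffre--Savin \cite{CRS10} on nonlocal minimal surfaces. For $0<s<1$, the fractional mean curvature at $x\in\pO$ and its integral are
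\[
H_s(x)={\rm p.v.}\int_{\R^n}\frac{\chi_{\R^n\setminus\Omega}(y)-\chi_\Omega(y)}{|y-x|^{n+s}}\,dy,
\qquad
M_s(\Omega)=\int_{\pO}H_s\,d\sigma .
\]
On a smooth boundary, $(1-s)H_s$ tends to a multiple of $H$ as $s\to1$. On a sphere of radius $r$ one has $H_s=\gamma_{n,s}r^{-s}$, where
\[
\gamma_{n,s}=\frac{2^{1-s}\pi^{\frac{n-1}{2}}\,\Gamma(\frac{1-s}{2})}{s\,\Gamma(\frac{n-s}{2})}.
\]

The same quantities appear in integral geometry. Lutwak--Xi--Yang--Zhang \cite{LXYZ} differentiated the chord integrals $I_q$ and obtained the chord measures $F_q(\Omega,\cdot)$, which are built from a Riesz potential $\widetilde V_{q-1}(\Omega,\cdot)$ on $\pO$. For $q=1-s$ this potential is a multiple of $H_s$, and
\[
F_{1-s}(\Omega,\sn)=\frac{s(1-s)}{n\omega_n}\,M_s(\Omega),
\]
where $\omega_n$ is the volume of the unit ball. Thus $M_s$ is, up to a constant, the total chord measure.

Cabr\'e--Cozzi--Csat\'o \cite{CCC23} proved a fractional Michael--Simon inequality on convex hypersurfaces. For $0<\tau<1$ and $p\ge1$ with $\tau p<n-1$, it reads
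\begin{equation}\label{MS}
\|g\|^p_{L^{p^*}(\pO)}\le C\Big([g]^p_{W^{\tau,p}(\pO)}+\int_{\pO}H_s^{\tau p/s}|g|^p\,d\sigma\Big),
\qquad p^*=\frac{(n-1)p}{n-1-\tau p},
\end{equation}
with $C$ independent of $\Omega$. The case $g=1$, $p=1$, $\tau=s$ is their fractional Aleksandrov--Fenchel inequality
\begin{equation}\label{AF}
S(\Omega)^{\frac{n-1-s}{n-1}}\le C(n,s)\,M_s(\Omega).
\end{equation}
Their proof rests on a pointwise lower bound for $H_s$. It does not give the best constant, and it needs convexity, which the classical Michael--Simon inequality does not. This leaves the following problem.

\medskip
{\bf The fractional Aleksandrov--Fenchel problem.} What is the best constant in \eqref{AF}, and which convex bodies attain it? Do \eqref{MS} and \eqref{AF} hold without convexity, with $|H_s|$ in place of $H_s$?
\medskip

The closest results known to us are recent. Liu--Lu--Sun \cite{LLS26} proved the Brunn--Minkowski inequality for fractional perimeters. Together with the fractional isoperimetric inequality, it shows that balls minimize $M_s$ among convex bodies of given \emph{volume}. This is weaker than minimality at given surface area. Lin--Yang--Yang--Yuan--Zhang \cite{LYYYZ26} and Frank--Ivanisvili \cite{FI26} in $\R^2$, and Fan--Li--Zhang \cite{FLZ26} in $\R^3$, proved that balls maximize the fractional perimeter at given surface area. In the plane, the sharp form of \eqref{AF} is the differential version of the comparison of parallel bodies used in \cite{LYYYZ26}, and we claim no novelty for it. For $n\ge3$, the best constant has to our knowledge not been determined for any $s\in(0,1)$.

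Our use of a curvature flow is motivated by Hu--Huang--Lu--Wang \cite{HHLW23}, who, building on \cite{HHL23}, found smooth solutions of the $L_p$ chord Minkowski problem for $q>3$. They normalize a curvature flow so that one functional is conserved and another decreases, and they control the boundary Riesz potential by differentiating it along the flow. We work with $0<q<1$, where the potential is hypersingular. We place the potential in the functional rather than in the speed, and we conserve the surface area. We use the flow
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=\frac{n-1}{H}\,\nu-X ,
\end{equation}
where $\nu$ is the outer unit normal. It is the flow that gives \eqref{Mink} in \cite{GL09}. There, monotonicity follows from Newton's pointwise inequality for the principal curvatures. For $M_s$ the derivative is a double integral whose integrand has no sign. Our main step, Theorem \ref{key}, bounds it by a weighted distance between $\Omega$ and the tangent balls of radius $(n-1)/H$.

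To state the result, we measure the distance from $\Omega$ to the family of all balls by
\[
\cA(\Omega)=r_\Omega^{-n}\inf\{|\Omega\triangle B|:\ B\subset\R^n\ \text{is a ball}\}.
\]

\begin{theo}\label{main}
Suppose $n\ge2$ and $0<s<1$. There is $c=c(n,s)>0$ such that every convex body $\Omega\subset\R^n$ satisfies
\begin{equation}\label{sharp}
\frac{1}{S(\Omega)}\int_{\pO}H_s\,d\sigma\ \ge\ \frac{\gamma_{n,s}}{r_\Omega^{\,s}}\,\big(1+c\,\cA(\Omega)^2\big).
\end{equation}
In particular, the best constant in \eqref{AF} is $\gamma_{n,s}^{-1}(n\omega_n)^{-s/(n-1)}$, and only balls attain it. The exponent $2$ in \eqref{sharp} cannot be lowered.
\end{theo}

No smoothness or symmetry is assumed. Letting $s\to1$ for a smooth body recovers \eqref{Mink}. The theorem also identifies the convex minimizers of the fractional Willmore energies studied by Blatt--Giacomin--Scheuer--Schikorra \cite{BGSS}.

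\begin{coro}\label{Will}
Suppose $n\ge2$, $0<s<1$ and $p\ge1$. Every convex body $\Omega\subset\R^n$ satisfies
\[
\int_{\pO}H_s^{\,p}\,d\sigma\ \ge\ n\omega_n\,\gamma_{n,s}^{\,p}\,r_\Omega^{\,n-1-sp},
\]
with equality only for balls. In particular, balls are the only convex minimizers of the scale invariant energy $\int_{\pO}H_s^{(n-1)/s}d\sigma$.
\end{coro}

The second question has a negative answer in general, even if one assumes $H_s\ge0$.

\begin{theo}\label{counter}
Suppose $n\ge2$ and $0<s<1$. There are smooth bounded open sets $E_k\subset\R^n$ with $H_s\ge0$ on $\partial E_k$ such that, for every $0<\beta<\frac{n-1}{n}$,
\[
S(E_k)^{-\frac{n-1-\beta}{n-1}}\int_{\partial E_k}H_s^{\beta/s}\,d\sigma\to0\qquad\text{as }k\to\infty .
\]
Hence, without convexity, \eqref{MS} fails when $\tau p<\frac{n-1}{n}$, and \eqref{AF} fails when $s<\frac{n-1}{n}$.
\end{theo}

The sets $E_k$ are unions of concentric shells. We do not decide whether convexity can be dropped for larger exponents.

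The paper is arranged as follows. Sec.~\ref{Sec2} collects basic facts on $H_s$ and $M_s$. In Sec.~\ref{Sec3} we differentiate $M_s$ along the flow. In Sec.~\ref{Sec4} we estimate this derivative, and in Sec.~\ref{Sec5} we compare it with the change of $\cA$. The results above are proved in Sec.~\ref{Sec6}.

\section{Preliminaries}
\label{Sec2}

Throughout, $n\ge2$ and $0<s<1$. A convex body is a compact convex subset of $\R^n$ with nonempty interior. We call it \emph{regular} if its boundary is smooth and has positive Gauss curvature. Regular bodies are dense in the Hausdorff metric. Surface area is continuous, and monotone under inclusion, on convex bodies. For these facts see \cite{S14}. We write $|\cdot|$ for volume, $\sigma$ for $(n-1)$-dimensional Hausdorff measure, $B(x,r)$ for an open ball, and $B_1$ for the closed unit ball. The isoperimetric inequality gives
\begin{equation}\label{Abound}
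\cA(\Omega)\le r_\Omega^{-n}|\Omega|\le\omega_n .
\end{equation}

{\bf Radial function and fractional mean curvature.} Let $\Omega$ be a convex body. At almost every $x\in\pO$ the outer normal $\nu(x)$ is unique. For such $x$ put
\[
T_x=\{y:(y-x)\cdot\nu(x)\le0\},\qquad S_x=\{u\in\sn:u\cdot\nu(x)<0\},
\]
and let $\rho_x(u)=\max\{r\ge0:x+ru\in\Omega\}$. The half-space $T_x$ contains $\Omega$ and has zero fractional mean curvature. Therefore
\begin{equation}\label{Hs}
H_s(x)=2\int_{T_x\setminus\Omega}\frac{dy}{|y-x|^{n+s}}=\frac2s\int_{S_x}\rho_x(u)^{-s}\,du .
\end{equation}
In the notation of \cite{LXYZ}, this is $\frac{2n}{s}\widetilde V_{-s}(\Omega,x)$. For a ball of radius $r$ we have $\rho_x(u)=2r|u\cdot\nu(x)|$, which gives $H_s=\gamma_{n,s}r^{-s}$.

\begin{lem}\label{cont}
The functional $M_s$ is finite and continuous on convex bodies. Moreover,
\begin{equation}\label{Jensen}
M_s(\Omega)\ge\frac{2\omega_{n-1}}{s}\,S(\Omega)\Big(\frac{\omega_{n-1}S(\Omega)}{n\omega_n|\Omega|}\Big)^{s}.
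\end{equation}
\end{lem}

\begin{proof}
By \eqref{Hs},
\[
H_s(x)=\int_{\R^n}\big(1-\chi_\Omega(x+z)-\chi_\Omega(x-z)\big)|z|^{-n-s}\,dz,
\]
and the integrand is nonnegative for almost every $z$. Also $\sigma(\pO\cap(\pO+z))=0$ for almost every $z$, by Fubini's theorem. Integrating in $x$, we get
\begin{equation}\label{cov}
M_s(\Omega)=\int_{\R^n}\big(S(\Omega)-S(\Omega\cap(\Omega+z))\big)|z|^{-n-s}\,dz .
\end{equation}
The function $S(\Omega\cap(\Omega+z))$ is the perimeter covariogram of \cite{AB15}.

Translate so that $B(0,r)\subset\Omega$. For $|z|<r$, convexity gives $(1-|z|/r)\Omega\subset\Omega\cap(\Omega+z)$. So the difference in \eqref{cov} lies between $0$ and $S(\Omega)\min\{1,(n-1)|z|/r\}$, and $M_s(\Omega)$ is finite. Now let $\Omega_j\to\Omega$. Then $\Omega_j\cap(\Omega_j+z)\to\Omega\cap(\Omega+z)$ for $z$ in the interior of $\Omega-\Omega$, while these sets are eventually empty for $z\notin\Omega-\Omega$. Dominated convergence proves continuity.

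Finally, consider the measure $|u\cdot\nu(x)|\,du\,d\sigma(x)$ on pairs $x\in\pO$, $u\in S_x$. Its mass is $\omega_{n-1}S(\Omega)$, and the integral of $\rho_x(u)$ against it is $n\omega_n|\Omega|$. Since $|u\cdot\nu|\le1$, \eqref{Jensen} follows from \eqref{Hs} and Jensen's inequality.
\end{proof}

{\bf Mean curvature balls.} Let $\Omega$ be regular. For $x\in\pO$ set
\[
R(x)=\frac{n-1}{H(x)},\qquad \xi(x)=x-R(x)\nu(x),\qquad B_x=B(\xi(x),R(x)).
\]
Thus $\partial B_x$ is tangent to $\pO$ at $x$ and has the same mean curvature there. For $y\in\R^n\setminus\{x\}$ define
\begin{equation}\label{not1}
\ell=|y-x|,\quad u=\frac{y-x}{\ell},\quad a=-u\cdot\nu(x),\quad \eta=\frac{\ell}{R(x)},\quad N=\nu(x)+2au .
\end{equation}
Then $|N|=1$ and $N\cdot u=a$. The field $N$ is normal to the spheres tangent to $\pO$ at $x$. It is the field used by H\'elein \cite{He94} to calibrate the planar isoperimetric inequality. Since
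\begin{equation}\label{power}
|y-\xi(x)|^2-R(x)^2=\ell^2\Big(1-\frac{2a}{\eta}\Big),
\end{equation}
we have $B_x=\{\eta<2a\}$. We compare $\Omega$ with $B_x$ by means of
\begin{equation}\label{Q}
Q(x)=\int_{\Omega\triangle B_x}\Big|1-\frac{2a}{\eta}\Big|\,\frac{dy}{\ell^{\,n+s}} .
\end{equation}

{\bf Chord coordinates.} If also $y\in\pO$, we put
\begin{equation}\label{not2}
b=u\cdot\nu(y),\qquad W=N\cdot\nu(y)=\nu(x)\cdot\nu(y)+2ab,\qquad e=1-W .
\end{equation}
By convexity, $a,b\in(0,1]$. From $W\le1$ and $\nu(x)\cdot\nu(y)\ge-1$ we obtain
\begin{equation}\label{e}
0\le e\le2(1-ab),\qquad |\nu(x)-\nu(y)|^2=4ab+2e .
\end{equation}
Exchanging $x$ and $y$ exchanges $a$ and $b$ and leaves $\ell$, $W$ and $e$ unchanged. As $\ell\to0$ we have $a,b=O(\ell)$ and $e=O(\ell^2)$, and $\eta$ is comparable to $\ell$. Hence all boundary integrands in Sec.~\ref{Sec4} are $O(\ell^{2-n-s})$, and the integrals converge absolutely.

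For fixed $x$, the map $y\mapsto u$ is a diffeomorphism from $\pO\setminus\{x\}$ onto $S_x$, with $\ell=\rho_x(u)$ and
\begin{equation}\label{jac}
du=b\,\ell^{1-n}\,d\sigma(y).
\end{equation}
In particular, \eqref{Hs} becomes
\begin{equation}\label{Hs2}
sH_s(x)=2\int_{\pO}b\,\ell^{1-n-s}\,d\sigma(y).
\end{equation}

\section{The flow equation and related functional}
\label{Sec3}

We use the following case of a theorem of Urbas \cite{U91}; see also Gerhardt \cite{G90}.

\begin{theo}\label{Urbas}
Let $\Omega_0$ be a regular convex body. The flow $\partial_tX=(n-1)H^{-1}\nu$ starting from $\partial\Omega_0$ has a smooth solution for all $t\ge0$. It bounds regular convex bodies $\widehat\Omega_t$, and $e^{-t}\widehat\Omega_t$ converges smoothly to a ball as $t\to\infty$.
\end{theo}

The bodies $\Omega_t=e^{-t}\widehat\Omega_t$ solve \eqref{flow}, which can be written as $\partial_tX=-\xi(X)$. For $n=2$ the theorem is elementary, because the support function of $\Omega_t$ then solves the heat equation on the circle.

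\begin{lem}\label{area}
The surface area $S(\Omega_t)$ is constant along \eqref{flow}.
\end{lem}

\begin{proof}
We have $\frac{d}{dt}S(\widehat\Omega_t)=\int RH\,d\sigma=(n-1)S(\widehat\Omega_t)$, and $S$ is homogeneous of degree $n-1$.
\end{proof}

For a regular body $\Omega$, define the dissipation
\begin{equation}\label{D}
\cD(\Omega)=\int_{\pO}\int_{\pO}R(x)\frac{|\nu(x)-\nu(y)|^2}{|x-y|^{n+s}}\,d\sigma(y)\,d\sigma(x)-sM_s(\Omega).
\end{equation}
The next lemma rests on the known linearization of $H_s$, compare \cite[Section 6]{FFMMM15}. We include a direct proof.

\begin{lem}\label{deriv}
Along \eqref{flow}, for every $T\ge0$,
\[
M_s(\Omega_0)-M_s(\Omega_T)=\int_0^T\cD(\Omega_t)\,dt .
\]
\end{lem}

\begin{proof}
For $\delta>0$ let $k_\delta(z)=(\delta^2+|z|^2)^{-(n+s)/2}$ and
\[
U_\delta(x,t)=\int_{\R^n}k_\delta(z)\,dz-2\int_{\widehat\Omega_t}k_\delta(x-y)\,dy .
\]
This function is smooth. With $\Sigma_t=\partial\widehat\Omega_t$, we have
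\[
\nabla U_\delta=2\int_{\Sigma_t}k_\delta(x-y)\nu(y)\,d\sigma(y),\qquad
\partial_tU_\delta=-2\int_{\Sigma_t}k_\delta(x-y)R(y)\,d\sigma(y).
\]
Since $k_\delta$ is even, it follows that
\begin{align*}
\frac{d}{dt}\int_{\Sigma_t}U_\delta\,d\sigma
&=\int_{\Sigma_t}\big(RH\,U_\delta+R\,\nu\cdot\nabla U_\delta+\partial_tU_\delta\big)\,d\sigma\\
&=(n-1)\int_{\Sigma_t}U_\delta\,d\sigma-\int_{\Sigma_t}\int_{\Sigma_t}R(x)k_\delta(x-y)|\nu(x)-\nu(y)|^2\,d\sigma\,d\sigma .
\end{align*}
For $x\in\Sigma_t$ we have $U_\delta(x,t)=2\int_{T_x\setminus\widehat\Omega_t}k_\delta(x-y)\,dy$, which increases to $H_s(x)$ as $\delta\downarrow0$. Integrate in $t$ and apply monotone convergence. We find that $M_s(\widehat\Omega_t)$ is locally absolutely continuous and that, for almost every $t$,
\[
\frac{d}{dt}M_s(\widehat\Omega_t)=(n-1-s)M_s(\widehat\Omega_t)-\cD(\widehat\Omega_t).
\]
Both $M_s$ and $\cD$ are homogeneous of degree $n-1-s$, and the lemma follows.
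\end{proof}

\section{The dissipation estimate}
\label{Sec4}

This section proves the following substitute for Newton's inequality. By Lemma \ref{deriv}, it shows that $M_s$ is nonincreasing along the flow.

\begin{theo}\label{key}
Every regular convex body $\Omega$ satisfies
\[
\cD(\Omega)\ \ge\ 2s\int_{\pO}Q(x)\,d\sigma(x).
\]
\end{theo}

We use the notation \eqref{not1} and \eqref{not2}. The first step is to add to $\cD$ a double integral that vanishes.

\begin{lem}\label{split}
Let $\theta=\frac{n-2-s}{n-1}$. Then $\cD(\Omega)=\int_{\pO}(J_1+J_2)\,d\sigma$, where
\begin{align*}
J_1(x)&=\int_{\pO}(\eta-2a)\Big(W-\frac{2b}{\eta}\Big)\,\ell^{1-n-s}\,d\sigma(y),\\
J_2(x)&=\int_{\pO}e\,\Big(\frac{2}{\eta}-\theta b\Big)\,\ell^{1-n-s}\,d\sigma(y).
\end{align*}
\end{lem}

\begin{proof}
Fix $x$, and let $\nabla^T$ and $\dive_T$ be the tangential gradient and divergence on $\pO$ in the variable $y$. With $z=y-x$ we have $N=\nu(x)-2(z\cdot\nu(x))z/\ell^2$. The tangential part $z^T=z-\ell b\,\nu(y)$ satisfies
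\[
|z^T|^2=\ell^2(1-b^2),\qquad -z^T\cdot\nu(x)=\ell\big(a+b\,\nu(x)\cdot\nu(y)\big).
\]
Hence
\[
\dive_TN=\frac2\ell\Big((n-1)a+a+b\,\nu(x)\cdot\nu(y)-2a(1-b^2)\Big)=\frac2\ell\big((n-2)a+bW\big).
\]
Also $N\cdot\nabla^T\ell=a-bW$. Therefore
\[
\dive_T(\ell^{2-n-s}N)=\ell^{1-n-s}\big(2(n-1)a-(n+s)(a-bW)\big).
\]
Apply the tangential divergence theorem on $\pO\setminus B(x,r)$. The tangential part of $N$ is $O(\ell)$, so the boundary term is $O(r^{1-s})$. Letting $r\to0$ gives
\begin{multline}\label{tang}
\int_{\pO}H(y)\,W\,\ell^{2-n-s}\,d\sigma(y)\\
=\int_{\pO}\big(2(n-1)a-(n+s)(a-bW)\big)\ell^{1-n-s}\,d\sigma(y).
\end{multline}

Write $\langle g\rangle=\int_{\pO}\int_{\pO}g\,\ell^{1-n-s}\,d\sigma\,d\sigma$. Integrate \eqref{tang} in $x$ and exchange $x$ and $y$ on the left. Since $H(x)\ell=(n-1)\eta$ and $\langle a\rangle=\langle b\rangle$, we obtain
\[
\langle\eta W\rangle=2\langle b\rangle-\frac{n+s}{n-1}\langle be\rangle .
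\]
By symmetry, $\langle aW\rangle=\langle bW\rangle=\langle b\rangle-\langle be\rangle$. Consequently
\begin{equation}\label{null}
\big\langle(\eta-2a)W-\theta be\big\rangle=0 .
\end{equation}
On the other hand, \eqref{D}, \eqref{e} and \eqref{Hs2} give
\[
\cD(\Omega)=\Big\langle\frac{4ab+2e}{\eta}-2b\Big\rangle=\Big\langle-(\eta-2a)\frac{2b}{\eta}+\frac{2e}{\eta}\Big\rangle .
\]
Adding \eqref{null} proves the lemma.
\end{proof}

The term $J_1(x)$ is the flux of a vector field that vanishes on $\partial B_x$. Within $T_x$, its divergence changes sign exactly on that sphere.

\begin{lem}\label{J1}
For every $x\in\pO$, $J_1(x)\ge2(1+s)Q(x)$.
\end{lem}

\begin{proof}
On $\R^n\setminus\{x\}$ consider the fields
\[
Y=N-\frac{2u}{\eta},\qquad V=\ell^{1-n-s}(\eta-2a)\,Y .
\]
Then $J_1(x)=\int_{\pO}V\cdot\nu\,d\sigma$. From $\ell\nabla\eta=\eta u$ and $\ell\nabla a=-(\nu(x)+au)$ we get $u\cdot\nabla a=0$ and $\ell N\cdot\nabla a=-(1-a^2)$. It follows that
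\begin{align*}
\ell\,Y\cdot\nabla(\eta-2a)&=(a\eta-2)+2(1-a^2)=a(\eta-2a),\\
\ell\dive Y&=2(n-1)a-\frac{2(n-2)}{\eta},\\
\ell\,Y\cdot\nabla\log\ell^{1-n-s}&=-(n-1+s)\Big(a-\frac2\eta\Big).
\end{align*}
Combining these three identities, we find
\begin{equation}\label{divV}
\dive V=\ell^{-n-s}(\eta-2a)\Big((n-s)a+\frac{2(1+s)}{\eta}\Big).
\end{equation}

Apply the divergence theorem to $V$ on $\Omega\setminus B(x,r)$ and on $B_x\setminus B(x,r)$, and subtract. There is no flux through $\partial B_x$, where $\eta=2a$. The two fluxes through $\partial B(x,r)$ cancel except on $\partial B(x,r)\cap(\Omega\triangle B_x)$. On this set $a=O(r)$, because $\pO$ and $\partial B_x$ are smooth and tangent at $x$. So the set has area $O(r^n)$, and $|V|=O(r^{1-n-s})$ on it. Its contribution is $O(r^{1-s})$. Hence
\[
J_1(x)=\lim_{r\to0}\int_{\R^n\setminus B(x,r)}(\chi_\Omega-\chi_{B_x})\dive V\,dy .
\]
Since $B_x=\{\eta<2a\}$, we have $(\chi_\Omega-\chi_{B_x})(\eta-2a)=\chi_{\Omega\triangle B_x}|\eta-2a|$. Moreover $a\ge0$ on $\Omega\cup B_x$, by convexity. Dropping the term $(n-s)a$ in \eqref{divV} gives the claim.
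\end{proof}

In particular $Q(x)$ is finite. For $n=2$ we have $\theta<0$, so $J_2\ge0$. For $n\ge3$ the integrand of $J_2$ may be negative, but only on chords that leave $B_x$. The next lemma absorbs this loss chord by chord.

\begin{lem}\label{J2}
For every $x\in\pO$, $J_2(x)\ge-2Q(x)$.
\end{lem}

\begin{proof}
Put $v=ab$ and $w=2/(\eta b)$, and regard them as functions of $u\in S_x$. Since $\theta\le1$ and $e\ge0$, \eqref{jac} and \eqref{e} give
\begin{equation}\label{J2a}
J_2(x)\ge-\int_{S_x}e\,(1-w)\,\rho_x^{-s}\,du\ge-2\int_{\{w<1\}}(1-v)(1-w)\,\rho_x^{-s}\,du .
\end{equation}
Let $\phi(\lambda)=\lambda-1-\log\lambda$, which is nonnegative for $\lambda>0$. Then
\begin{equation}\label{phi}
\phi(vw)=\phi(v)+\phi(w)+(1-v)(1-w)\ge(1-v)(1-w).
\end{equation}
Fix $u$ with $w<1$, and write $\rho=\rho_x(u)$ and $\rho_*=2aR(x)$. Then $\rho_*/\rho=vw<1$. The points $x+ru$ with $\rho_*<r<\rho$ lie in $\Omega\setminus B_x$. In polar coordinates about $x$, their contribution to $Q(x)$ is
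\[
\int_{\rho_*}^{\rho}\Big(1-\frac{\rho_*}{r}\Big)\frac{dr}{r^{1+s}}
\ge\rho^{-s}\int_{\rho_*}^{\rho}\Big(1-\frac{\rho_*}{r}\Big)\frac{dr}{r}
=\rho^{-s}\phi(vw).
\]
By \eqref{phi}, the last integral in \eqref{J2a} is therefore at most $Q(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Lemmas \ref{J1} and \ref{J2} give $J_1+J_2\ge2sQ$. Integrate over $\pO$ and use Lemma \ref{split}.
\end{proof}

\section{The asymmetry estimate}
\label{Sec5}

The estimate of Sec.~\ref{Sec4} already yields the best constant. To obtain the remainder in \eqref{sharp}, and with it the equality case for nonsmooth bodies, we show that $Q$ controls the speed of the flow up to a translation. Flows have been used before to prove stability of local curvature inequalities, see for example \cite{Sch}. In this section all constants depend only on $n$ and $s$.

\begin{lem}\label{speed}
Let $\Omega$ be a regular convex body with centroid $\bar x$. Assume $r_\Omega=1$ and $M_s(\Omega)\le2M_s(B_1)$. Then
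\[
\cA(\Omega)\,|\xi(x)-\bar x|\le C\,Q(x)\qquad\text{for all }x\in\pO .
\]
\end{lem}

\begin{proof}
By \eqref{Jensen}, $|\Omega|\ge c$. The inradius $\varrho$ of a convex body is at least $|\Omega|/S(\Omega)$, so $\varrho\ge c$. The body contains a cone whose base is an $(n-1)$-ball of radius $\varrho$ and whose height is at least $\frac12\operatorname{diam}\Omega$. Since $|\Omega|\le\omega_n$, it follows that $\operatorname{diam}\Omega\le L$ for some $L=L(n,s)$.

Fix $x$ and write $R=R(x)$, $\xi=\xi(x)$. By \eqref{power},
\[
Q(x)=\int_{\Omega\triangle B_x}\frac{\big||y-\xi|^2-R^2\big|}{|y-x|^{n+s+2}}\,dy .
\]

Case 1: $R\le L$. Put $\mu=|\Omega\triangle B_x|$. Every $y\in\Omega\cup B_x$ satisfies $|y-x|\le2L$ and $|y-\xi|\le2L$. As $n\ge2$, the set of such $y$ with $||y-\xi|^2-R^2|<\lambda$ has volume at most $C_1\lambda$. Choosing $\lambda=\mu/(2C_1)$, we get $Q(x)\ge c\mu^2$. On the other hand, $\cA(\Omega)\le\mu$ and
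\[
|\Omega|\,|\bar x-\xi|=\Big|\int_{\R^n}(\chi_\Omega-\chi_{B_x})(y)\,(y-\xi)\,dy\Big|\le2L\mu .
\]
This proves the claim in Case 1.

Case 2: $R>L$. Every point $y$ of the ball $B(x-\frac54L\nu(x),\frac14L)$ satisfies
\[
L<|y-x|<\tfrac32L,\qquad |y-\xi|\le\tfrac12L+(R-L)=R-\tfrac12L .
\]
Thus this ball lies in $B_x\setminus\Omega$, and $R^2-|y-\xi|^2\ge RL/2$ on it. Hence $Q(x)\ge cR$. Since $|\xi-\bar x|\le2R$, the claim follows from \eqref{Abound}.
\end{proof}

\begin{lem}\label{asym}
Let $\Omega_t$ solve \eqref{flow}, where $\Omega_0$ is regular, $r_{\Omega_0}=1$ and $M_s(\Omega_0)\le2M_s(B_1)$. Then, for every $T\ge0$,
\[
\cA(\Omega_0)^2-\cA(\Omega_T)^2\le C\big(M_s(\Omega_0)-M_s(\Omega_T)\big).
\]
\end{lem}

\begin{proof}
By Lemmas \ref{area} and \ref{deriv} and Theorem \ref{key}, every $\Omega_t$ satisfies the assumptions of Lemma \ref{speed}. On bodies with $r_\Omega=1$, the functional $\cA$ is translation invariant and satisfies $|\cA(\Omega)-\cA(\Omega')|\le|\Omega\triangle\Omega'|$. In particular $t\mapsto\cA(\Omega_t)$ is locally Lipschitz.

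Fix $t$ and let $\bar x$ be the centroid of $\Omega_t$. The smooth family $h\mapsto\Omega_{t+h}+h\bar x$ has normal velocity $(\bar x-\xi)\cdot\nu$ at $h=0$. So
\[
|(\Omega_{t+h}+h\bar x)\triangle\Omega_t|\le|h|\int_{\partial\Omega_t}|\xi-\bar x|\,d\sigma+o(h).
\]
By Lemma \ref{speed} and Theorem \ref{key}, for almost every $t$,
\[
\Big|\frac{d}{dt}\cA(\Omega_t)^2\Big|\le2\cA(\Omega_t)\int_{\partial\Omega_t}|\xi-\bar x|\,d\sigma\le C\int_{\partial\Omega_t}Q\,d\sigma\le C\,\cD(\Omega_t).
\]
Integrate in $t$ and apply Lemma \ref{deriv}.
\end{proof}

\section{Proofs of the main results}
\label{Sec6}

\begin{proof}[Proof of Theorem \ref{main}]
Both sides of \eqref{sharp} are continuous on convex bodies, by Lemma \ref{cont}, and they have the same homogeneity. We may therefore assume that $\Omega$ is regular and $r_\Omega=1$. The inequality then reads
\begin{equation}\label{goal}
M_s(\Omega)\ge M_s(B_1)\big(1+c\,\cA(\Omega)^2\big).
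\end{equation}
If $M_s(\Omega)>2M_s(B_1)$, this holds for any $c\le\omega_n^{-2}$, by \eqref{Abound}. Otherwise, run the flow \eqref{flow} from $\Omega_0=\Omega$. By Theorem \ref{Urbas} and Lemma \ref{area}, $\Omega_T$ converges to a ball of radius $1$. So $\cA(\Omega_T)\to0$ and $M_s(\Omega_T)\to M_s(B_1)$. Letting $T\to\infty$ in Lemma \ref{asym} gives \eqref{goal}.

A convex body with $\cA(\Omega)=0$ is a ball. This gives the best constant in \eqref{AF} and the equality case.

It remains to discuss the exponent. Let $\Omega^\lambda=\{y:y\cdot Ay\le1\}$ with $A=\operatorname{diag}(1+\lambda,1,\dots,1)$ and $|\lambda|$ small. Then
\[
\rho_x(u)=\frac{2\,|u\cdot\nu(x)|\,|Ax|}{u\cdot Au}.
\]
Parametrize $\partial\Omega^\lambda$ by its normal. The singular factor $|u\cdot\nu|^{-s}$ in \eqref{Hs} is then independent of $\lambda$, so $r_{\Omega^\lambda}^{\,s}M_s(\Omega^\lambda)/S(\Omega^\lambda)$ is a smooth function of $\lambda$. It has a minimum at $\lambda=0$, and hence equals $\gamma_{n,s}+O(\lambda^2)$. Since $\cA(\Omega^\lambda)$ is comparable to $|\lambda|$, the exponent $2$ cannot be lowered.
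\end{proof}

\begin{proof}[Proof of Corollary \ref{Will}]
By Jensen's inequality and \eqref{sharp}, the mean value of $H_s^{\,p}$ on $\pO$ is at least $\gamma_{n,s}^{\,p}r_\Omega^{-sp}(1+c\,\cA(\Omega)^2)^p$. Multiply by $S(\Omega)=n\omega_nr_\Omega^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
It is well known that a periodic stack of slabs and gaps of equal width has $H_s=0$. We construct a bounded radial analogue. Let
\[
P_s(E)=\int_E\int_{\R^n\setminus E}\frac{dy\,dx}{|x-y|^{n+s}}=\int_{\R^n}\frac{|E\setminus(E+z)|}{|z|^{n+s}}\,dz
\]
be the fractional perimeter, and let $S(E)$ be the perimeter. From $|E\setminus(E+z)|\le\min\{|E|,|z|S(E)\}$ we get
\begin{equation}\label{interp}
P_s(E)\le C(n,s)\,|E|^{1-s}S(E)^s .
\end{equation}
We also use the first variation formula \cite[Theorem 6.1]{FFMMM15}: if $E$ is smooth and bounded, the derivative of $P_s$ along the flow of a smooth vector field $Z$ is $\int_{\partial E}H_s\,Z\cdot\nu\,d\sigma$.

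Fix $k\ge1$ and consider the sets
\[
E=\bigcup_{i=1}^k\{r_{2i-1}<|x|<r_{2i}\},\qquad 0\le r_1\le\dots\le r_{2k}\le1 .
\]
By \eqref{interp} and the inequality $|P_s(E)-P_s(E')|\le P_s(E\triangle E')$, the function $P_s(E)$ is continuous in $(r_1,\dots,r_{2k})$. So it attains its maximum. Let $E_k$ be the interior of the closure of a maximizer. It is a smooth open set, bounded by at most $2k$ distinct concentric spheres. By symmetry, $H_s$ is constant on each of them.

The largest sphere is $\sn$, since otherwise a dilation would increase $P_s$. Every other sphere can be moved slightly inward and outward within the class. Hence $H_s=0$ on $\partial E_k\setminus\sn$. The first variation formula with $Z(x)=x$ now gives
\[
n\omega_n\,H_s\big|_{\sn}=(n-s)P_s(E_k).
\]
Thus $H_s\ge0$ on $\partial E_k$, and by \eqref{interp},
\begin{equation}\label{up}
\int_{\partial E_k}H_s^{\beta/s}\,d\sigma\le C\,S(E_k)^{\beta}
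\end{equation}
with $C$ independent of $k$.

Next take the competitor $E$ with $r_i=i/(2k)$. It has volume at least $\omega_n/2$. For each $x\in E$, the set $B(x,1/k)\setminus E$ contains a ball of radius $1/(4k)$. Hence $P_s(E_k)\ge P_s(E)\ge ck^s$, and \eqref{interp} shows that $S(E_k)\to\infty$. Finally, $\beta<\frac{n-1}{n}$ is equivalent to $\beta<\frac{n-1-\beta}{n-1}$. So \eqref{up} gives the stated limit. Taking $\beta=\tau p$ and $g=1$ contradicts \eqref{MS}, and taking $\beta=s$ contradicts \eqref{AF}.
\end{proof}

\end{document}
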